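\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\newcommand{\les}{\lesssim}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Wave maps in the weak critical Besov norm]{On the global regularity of wave maps\\ in the weak critical Besov norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wave maps on $\R^{n+1}$, $n\ge4$, are globally regular if their data are small in $\dot B^{n/2}_{2,\infty}$. No symmetry is assumed. The critical Sobolev norm, which must be small in the theorems of Tao, Klainerman--Rodnianski, Shatah--Struwe and Tataru, may be arbitrarily large. For compact targets we also prove existence and uniqueness for rough small data in this space, and obtain self-similar solutions without symmetry. The main ingredient is a Strichartz estimate for connections which are small on each dyadic scale but not summable over the scales.
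\end{abstract}

\maketitle

\section{Introduction}

Let $\NN$ be a complete Riemannian manifold and give $\R^{n+1}$ the metric $\mathrm{diag}(-1,1,\dots,1)$. A map $\phi:\R^{n+1}\to\NN$ is a wave map if $\overline\nabla^\alpha\pr_\alpha\phi=0$, where $\overline\nabla$ is the pull-back of the Levi-Civita connection. Greek indices run from $0$ to $n$, Latin coordinate indices run from $1$ to $n$, and repeated indices are summed. We write $\pr$ for the space-time gradient and $\nabla$ for the spatial one. Since the equation is reversible, we consider only $t\ge0$.

\begin{definition}
A \emph{bounded target} is a complete manifold $\NN$ together with a Euclidean vector bundle $E\to\NN$ of rank $L$ and a metric connection on $E$, such that
\begin{itemize}
\item $T\NN$, with its own metric and connection, is a parallel subbundle of $E$;
\item the curvature $R$ of $E$ and all its covariant derivatives are bounded.
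\end{itemize}
The target is \emph{framed} if $E$ has a global orthonormal frame $(e_a)$ whose covariant derivatives of all orders are bounded.
\end{definition}

\begin{remark}\label{examples}
The basic example is $E=T\NN$, where only the curvature of $\NN$ is restricted. The complete bounded parallelizable manifolds of \cite{KR} are framed, with $E=T\NN$. A complete submanifold of $\R^L$ whose second fundamental form has bounded covariant derivatives of all orders $\ge0$ is also framed. In that case $E=\NN\times\R^L$ carries the sum of the tangential and normal connections, and $(e_a)$ is the standard basis. This covers every compact manifold.
\end{remark}

In an orthonormal frame of $\phi^*E$ the derivatives $\pr_\alpha\phi$ have components $\Phi_\alpha\in\R^L$. The connection becomes $D_\alpha=\pr_\alpha+A_\alpha$, with real antisymmetric matrices $A_\alpha$. For a wave map,
\begin{gather}
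D_0\Phi_0=D_j\Phi_j,\qquad D_\alpha\Phi_\beta=D_\beta\Phi_\alpha,\label{divcurl}\\
F_{\alpha\beta}:=\pr_\alpha A_\beta-\pr_\beta A_\alpha+[A_\alpha,A_\beta]=R(\Phi_\alpha,\Phi_\beta).\label{curv}
\end{gather}
We prescribe the data $\phi[0]=(\phi(0),\pr_t\phi(0))=(\varphi,\psi)$. With $P_k$ the Littlewood--Paley projections, recall that $\|f\|_{\dot B^s_{2,q}}=\|(2^{ks}\|P_kf\|_{L^2})_k\|_{\ell^q}$. Thus $\dot B^s_{2,2}=\dot H^s$.

\begin{definition}\label{data}
\emph{Smooth data} consist of a smooth pair $(\varphi,\psi)$ and an orthonormal frame of $\varphi^*E$. We require that in this frame the components $\Phi^\circ$ of $(\psi,\nabla\varphi)$ and the connection $A^\circ=(A^\circ_1,\dots,A^\circ_n)$ belong to $H^\infty=\bigcap_mH^m$. We set
\[
\|\phi[0]\|_{\dot B^s_{2,q}}=\|\Phi^\circ\|_{\dot B^{s-1}_{2,q}}+\|A^\circ\|_{\dot B^{s-1}_{2,q}}.
\]
For a framed target we use the frame $e_a\circ\varphi$ and, as in \cite{KR}, omit the second term.
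\end{definition}

\begin{main}
Let $n\ge4$ and let $\NN$ be a bounded target. There are $\eps,C>0$ such that all smooth data with
\begin{equation}\label{small}
\|\phi[0]\|_{\dot B^{n/2}_{2,\infty}}\le\eps
\end{equation}
generate a unique global smooth wave map. In a suitable orthonormal frame of $\phi^*E$,
\begin{equation}\label{bound}
\sup_{t\ge0}\|\Phi(t)\|_{\dot B^{s-1}_{2,q}}\le C\|\phi[0]\|_{\dot B^s_{2,q}},\qquad \tfrac n2\le s\le\tfrac n2+1,\quad1\le q\le\infty .
\end{equation}
For a framed target, \eqref{bound} holds in the frame $e_a\circ\phi$.
\end{main}

Global regularity for data small in $\dot B^{n/2}_{2,1}$, $n\ge4$, is due to Tataru \cite{Ta1}. Tao \cite{T1,T2} reached $\dot H^{n/2}$ for spherical targets, and Klainerman and Rodnianski \cite{KR} did so for bounded parallelizable targets when $n\ge5$. Shatah--Struwe \cite{SS} and Nahmod--Stefanov--Uhlenbeck \cite{NSU} treated $n\ge4$ in the Coulomb gauge. Krieger \cite{Kr} treated the hyperbolic plane in two dimensions, and Tataru \cite{Ta2} uniformly embedded targets for all $n\ge2$. All these theorems require at least that the $\dot H^{n/2}$ norm be small.

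Condition \eqref{small} uses the weakest norm in the scale $\dot B^{n/2}_{2,q}$. For example, let $\varphi$ be constant and $\psi=c\eps\sum_{k=1}^K2^kh_k(2^kx)$, where the $h_k$ are Schwartz functions with spectrum near $|\xi|=1$ and $\|h_k\|_{L^2}=1$. Then \eqref{small} holds for a small absolute $c$, while the $\dot H^{n/2}$ norm is comparable to $\eps\sqrt K$.

The closest earlier result is that of Germain \cite{G}. Following Planchon's work \cite{P} on power nonlinearities, he solved the \emph{equivariant} problem for small data in Besov spaces of this type. Equivariant solutions with infinite critical Sobolev norm are also studied in \cite{CK,SSW}. To our knowledge, no theorem under \eqref{small} was available without symmetry.

\begin{remark}
Some smallness is necessary, since smooth data can blow up \cite{CST}. We make no claim for $n=2,3$. The constants depend on $n$, $L$ and the bounds for finitely many derivatives of $R$ and $e_a$; we have not minimized their number.
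\end{remark}

For a compact target $\NN\subset\R^L$ the equation reads $\Box\phi=\II_\phi(\pr^\alpha\phi,\pr_\alpha\phi)$, where $\II$ is the second fundamental form. Here the smoothness assumption can be removed. By a \emph{weak solution} we mean an $\NN$-valued distributional solution in $C_tH^1_{loc}\cap C^1_tL^2_{loc}$. Put
\[
\|f\|_S=\sup_k\Big(2^{k(\frac n2-1)}\|P_kf\|_{L^\infty_tL^2_x}+2^{k(\frac n7-\frac12)}\|P_kf\|_{L^2_tL^7_x}\Big).
\]

\begin{theorem}\label{rough}
Let $n\ge4$ and let $\NN\subset\R^L$ be compact. There are $\eps,\eps_1>0$ with the following property. Let $\varphi:\R^n\to\NN$ be measurable, let $\psi\in T_\varphi\NN$ almost everywhere, and assume $\|(\psi,\nabla\varphi)\|_{\dot B^{n/2-1}_{2,\infty}}\le\eps$. Then there is exactly one global weak solution with these data and $\|\pr\phi\|_S\le\eps_1$. It satisfies $\|\pr\phi\|_S\les\eps$, and \eqref{bound} holds with $\Phi=\pr\phi$.
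\end{theorem}

\begin{corollary}\label{selfsim}
In the setting of Theorem \ref{rough}, let $\varphi$ and $\psi$ be homogeneous of degrees $0$ and $-1$. If $(\psi,\nabla\varphi)$ is sufficiently small in $C^n(\mathbb S^{n-1})$, then the solution exists and satisfies $\phi(\lambda t,\lambda x)=\phi(t,x)$ for all $\lambda>0$.
\end{corollary}

The only local theory we need is the classical one.

\begin{theorem}\label{local}
Smooth data generate a unique smooth wave map on a maximal interval $[0,T^*)$. For $T<T^*$, all covariant derivatives of $\pr\phi$ lie in $L^\infty([0,T];L^2\cap L^\infty)$. If $T^*<\infty$, then $\int_0^{T^*}\|\pr\phi\|_{L^\infty}dt=\infty$.
\end{theorem}

For compact targets this is the usual energy method, see \cite{SSbook}, and the general case reduces to that one. Indeed, the distance from $\varphi(x)$ to a fixed point has gradient in $L^2\cap L^\infty$, so it is bounded. As long as the integral above is finite, $\phi$ therefore stays in a compact set, which is isometric to part of a closed manifold.

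We now describe the difficulty. In \cite{KR,SS} the connection is gauged to a quadratic expression with $\|P_kA\|_{L^1L^\infty}\les c_k^2$, where $(c_k)$ is a frequency envelope of the data. It is then a perturbation because $\sum c_k^2$ is small. Under \eqref{small} this sum is not controlled, and on a time interval of length $T$ the same argument loses a factor $T^{C\eps^2}$ at frequency one.

We remove the loss as follows. The low frequencies of $A$ enter through a skew-adjoint operator, so they cause no loss in $L^2$. Moreover, $P_kA$ lies in $L^1L^r$ for some \emph{finite} $r$. This gives a fixed power gain in the interaction of distant times, which beats $T^{C\eps^2}$.

\section{Notation, product estimates and main proposition}

The symbol of $P_k$ is real, radial and supported in $2^{k-1}\le|\xi|\le2^{k+1}$. The projections $P_{\le k}$, $P_{[j,k]}$ are defined accordingly. We use the same letter for a symbol and its Fourier multiplier. Finiteness of a homogeneous norm of $f$ includes the requirement that $P_{\le k}f\to0$ as $k\to-\infty$. On a time interval $I$ we set
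\begin{align*}
\|f\|_{S_k}&=2^{k(\frac n2-1)}\|f\|_{L^\infty L^2}+2^{k(\frac n7-\frac12)}\|f\|_{L^2L^7},\\
\|f\|_{Z_k}&=2^{k(\frac n2-1)}\|f\|_{L^\infty L^2}+2^{k\frac{n-1}2}\|f\|_{L^2L^2}+2^{k\frac n7}\|f\|_{L^1L^7}.
\end{align*}
The exponent $7$ is chosen because $\frac{2(n-1)}{n-3}\le6<7<2n$ for all $n\ge4$.

Write $f^S_k=\|P_kf\|_{S_k}$ and $f^Z_k=\|P_kf\|_{Z_k}$. Let $\|f\|_S$, $\|f\|_Z$ be the suprema of these sequences, and let $B=\dot B^{n/2-1}_{2,\infty}$. The letter $\ell$ stands for any of the sequence norms
\[
\|x\|_\ell=\|(2^{\sigma k}x_k)_k\|_{\ell^q},\qquad0\le\sigma\le1,\quad1\le q\le\infty .
\]
We put $\|f\|_{\ell S}=\|f^S\|_\ell$, $\|f\|_{\ell Z}=\|f^Z\|_\ell$ and $\ell B=\dot B^{n/2-1+\sigma}_{2,q}$. All these norms are finite on $C(I;H^\infty)$ when $I$ is compact. By Young's inequality the operator
\[
(\KK x)_k=\sum_{j\ge k}2^{-(j-k)/14}x_j+\sum_{j<k}2^{-3(k-j)/2}x_j
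\]
is bounded on every $\ell$, uniformly in $\sigma$ and $q$.

The rescaling $f\mapsto2^jf(2^jt,2^jx)$ of $\Phi$ and $A$ preserves \eqref{divcurl} and \eqref{curv}, and shifts the sequences $f^S$, $f^Z$. Since no constant will depend on $I$, dyadic estimates need only be proved for $k=0$. Bernstein's inequality gives
\begin{equation}\label{bern}
\begin{gathered}
\|P_{\le k}f\|_{L^\infty L^\infty}\les2^k\|f\|_S,\qquad\|P_{\le k}f\|_{L^2L^\infty}\les2^{k/2}\|f\|_S,\\
f^S_k+\|P_kf\|_{L^1L^\infty}\les f^Z_k .
\end{gathered}
\end{equation}

We use the endpoint Strichartz estimate of Keel and Tao \cite{KT} in the following dual form. If $n\ge4$ and $\nu$ is a smooth symbol supported in an annulus, then
\begin{equation}\label{KT}
\Big\|\int\nu e^{-is|\nabla|}f(s)\,ds\Big\|_{L^2}\les\|f\|_{L^2L^{6/5}}.
\end{equation}

The next two lemmas also hold at a fixed time, with $B$ in place of $S$ and $Z$. This is the case in which $I$ is a point.

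\begin{lemma}\label{bil}
We have $2^{-k}(fg)^Z_k\les\|f\|_S(\KK g^S)_k+\|g\|_S(\KK f^S)_k$. Consequently
\[
\||\nabla|^{-1}(fg)\|_{\ell Z}\les\|f\|_S\|g\|_{\ell S}+\|g\|_S\|f\|_{\ell S}.
\]
\end{lemma}

\begin{proof}
Take $k=0$. Suppose one factor has frequency $\sim1$ and the other has frequency $\les1$. By \eqref{bern} the three components of $Z_0$ are bounded by the products
\[
L^\infty L^2\cdot L^\infty L^\infty,\qquad L^\infty L^2\cdot L^2L^\infty,\qquad L^2L^7\cdot L^2L^\infty .
\]
In the remaining terms both frequencies are $\sim2^j$ with $j>0$. We estimate the product in $L^\infty L^1$, $L^2L^2$ and $L^1L^{7/2}$, using
\[
L^\infty L^2\cdot L^\infty L^2,\qquad L^\infty L^2\cdot L^2L^\infty,\qquad L^2L^7\cdot L^2L^7,
\]
and then apply Bernstein's inequality to $P_0$. This produces the factors $2^{-j(n-2)}$, $2^{-j(n-3)/2}$ and $2^{-j(2n/7-1)}$. Each is at most $2^{-j/7}$.
\end{proof}

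Let $m_0=\lfloor n/2\rfloor+2$, and let $*$ denote any bilinear map with constant coefficients.

\begin{lemma}\label{mult}
Assume $\|\Theta\|_S\le1$. Let $h^{(0)},\dots,h^{(m_0)}$ be arrays of smooth functions, bounded by $M$, with $\nabla h^{(i)}=h^{(i+1)}*\Theta$ for $i<m_0$. Then
\[
\|h^{(0)}f\|_{\ell S}\les_M\|f\|_{\ell S}+\|f\|_S\|\Theta\|_{\ell S}.
\]
\end{lemma}

\begin{proof}
Write $h=h^{(0)}$. We first show that
\begin{equation}\label{hk}
2^{kn/2}\|P_kh\|_{L^\infty L^2}\les(\KK\Theta^S)_k .
\end{equation}
Take $k=0$, fix a time, and split $\Theta=\Theta'+\Theta''$ with $\Theta'=P_{\le0}\Theta$. Each derivative of $\Theta'$ is $O(1)$ in $L^\infty$, and $\|\Theta''\|_{L^2}\les(\KK\Theta^S)_0$. Induction on $m\le m_0$ gives
\[
\nabla^mh=\sum h^{(l)}*\nabla^{m_1}\Theta'*\dots*\nabla^{m_l}\Theta'+\sum_{i<m}\nabla^iG_i,\qquad\|G_i\|_{L^2}\les\|\Theta''\|_{L^2},
\]
where $\sum_{r=1}^l(m_r+1)=m$ in the first sum. Indeed, whenever a derivative of $h^{(l)}$ produces $\Theta''$, we move that term to the second sum and do not expand it further.

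Now take $m=m_0$. In the first sum, decompose each $\Theta'$ dyadically. Put the piece with the highest frequency $2^j$ in $L^2$ and the others in $L^\infty$. The result is bounded by $\sum_{j\le0}2^{j(m_0-n/2)}\Theta^S_j$. Since $m_0-n/2\ge3/2$ and $\|P_0h\|_{L^2}\les\|P_0\nabla^{m_0}h\|_{L^2}$, we obtain \eqref{hk}.

Next write
\[
P_0(hf)=P_0(h\,P_{>-5}f)+P_0(P_{[-2,2]}h\cdot P_{\le-5}f).
\]
For $j\ge0$ we have $\|P_jf\|_{S_0}\le2^{-j/14}f^S_j$, so the first term is $O((\KK f^S)_0)$ in $S_0$. By \eqref{hk} and \eqref{bern}, the second is $O(\|f\|_S(\KK\Theta^S)_0)$.
\end{proof}

Write $A_x=(A_1,\dots,A_n)$. Lemma \ref{mult} applies, with $\Theta=(\Phi,A_x)$, to the components along $\phi$ of any tensor on $\NN$ whose covariant derivatives are bounded. One takes for $h^{(i)}$ the components of the tensor and of its first $i$ covariant derivatives.

We call a frame a \emph{Coulomb frame} on a compact interval $I$ if $\pr_jA_j=0$, $\Phi,A_x\in C^1(I;H^\infty)$ and $A_0\in C(I;H^\infty)$.

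\begin{proposition}[Main Proposition]\label{mainprop}
There is $\delta_1>0$ with the following property. Let $\phi$ be a smooth wave map with a Coulomb frame on $I=[0,T]$, and assume
\begin{equation}\label{boot}
\delta:=\|\Phi\|_S+\|A_x\|_S\le\delta_1 .
\end{equation}
Then $\|\Phi\|_{\ell S}+\|A\|_{\ell S}\les\|\Phi(0)\|_{\ell B}$ for every $\ell$, uniformly in $T$.
\end{proposition}

We prove this in Sections 3 and 4. Section 5 constructs the frame and proves the Main Theorem, and Section 6 treats rough data.

\section{Reduction to a linear equation}

Throughout this section we assume \eqref{boot}, with $\delta_1$ small.

\begin{lemma}\label{conn}
We have $\|A\|_{\ell Z}\les\delta\|\Phi\|_{\ell S}$ and $\|A\|_Z+\||\nabla|^{-1}\pr_tA_x\|_Z\les\delta^2$.
\end{lemma}

\begin{proof}
Let $X_\ell=\|\Phi\|_{\ell S}+\|A_x\|_{\ell S}$. Lemma \ref{mult} gives $\|R\,\Phi\|_{\ell S}\les X_\ell$, so Lemma \ref{bil} gives $\||\nabla|^{-1}F\|_{\ell Z}\les\delta X_\ell$. The divergence of \eqref{curv} is
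\begin{equation}\label{ell}
\Delta A_\beta=\pr_j\big(F_{j\beta}-[A_j,A_\beta]\big).
\end{equation}
Hence
\[
\|A\|_{\ell Z}\les\delta X_\ell+\delta\|A\|_{\ell S}+\|A\|_SX_\ell .
\]
All these norms are finite. The choice $\sigma=0$, $q=\infty$ gives $\|A\|_Z\les\delta^2$. The estimate for general $\ell$ then follows by absorption. For the time derivative use $\pr_tA_j=\pr_jA_0+F_{0j}-[A_0,A_j]$ and Lemma \ref{bil}.
\end{proof}

Put $\Psi=P_0\Phi$, $a=P_{\le-10}A$ and $\DD_\alpha=\pr_\alpha+a_\alpha$. By Lemma \ref{conn} and \eqref{bern},
\begin{equation}\label{low}
\|a\|_{L^\infty L^\infty}+\|a\|_{L^2L^\infty}+\|\nabla a\|_{L^1L^\infty}+\|\pr_ta_j\|_{L^1L^\infty}\les\delta .
\end{equation}
We have no such bound for $\|a\|_{L^1L^\infty}$.

Let $\Pi$ be a real radial smooth symbol, supported in $\frac18\le|\xi|\le8$ and equal to $1$ on $\frac14\le|\xi|\le4$. Let $\RR_j=\pr_j|\nabla|^{-1}$, and define
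\begin{equation}\label{V}
V(t)=-\Pi a_0\Pi-\tfrac i2\Pi(a_j\RR_j+\RR_ja_j)\Pi .
\end{equation}
Both $a_\alpha$ and $\RR_j$ are skew-adjoint on $L^2(\R^n;\mathbb C^L)$, and hence so is $V(t)$. Finally set
\[
\mathsf e=\delta\,\big(\KK(\Phi^S+A^Z)\big)_0 .
\]

\begin{proposition}\label{reduce}
There is a function $w=\Pi w$ such that $\|w(0)\|_{L^2}\les\|\Psi(0)\|_{L^2}$ and
\begin{gather}
\|\pr_tw-i|\nabla|w-Vw\|_{L^1L^2}\les\mathsf e,\label{weq}\\
\|\Psi\|_{S_0}\les\|w\|_{S_0}+\mathsf e.\label{recover}
\end{gather}
\end{proposition}

\begin{proof}
Write $f\equiv g$ if $\|f-g\|_{L^1L^2}\les\mathsf e$. The functions to which we apply operators below have spectrum where $\Pi=1$. On them, $\pr_j$, $|\nabla|$ and $\RR_j$ act as smooth compactly supported multipliers. Any such multiplier $\mu$ satisfies
\[
\|[\mu,a]h\|_{L^2}\les\|\nabla a\|_{L^\infty}\|h\|_{L^2}.
\]
By \eqref{low}, a term which is linear in $\Psi$ is therefore $\equiv0$ as soon as it contains such a commutator, a factor $\nabla a$ or $\pr_ta_j$, or two factors $a$.

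We begin with the decomposition
\begin{align*}
P_0(A\Phi)-a\Psi={}&[P_0,a]P_{[-3,3]}\Phi+P_0\big(P_{(-10,15]}A\cdot P_{\le10}\Phi\big)\\
&+\sum_{j>10}P_0\big(P_{[j-3,j+3]}A\cdot P_j\Phi\big).
\end{align*}
The first term is a commutator. We estimate the second by $L^2L^2\cdot L^2L^\infty$ and the third by $L^1L^\infty\cdot L^\infty L^2$. Thus $P_0(A\Phi)\equiv a\Psi$, and \eqref{divcurl} gives
\[
\DD_0\Psi_0\equiv\DD_j\Psi_j,\qquad\DD_0\Psi_j\equiv\DD_j\Psi_0 .
\]

Set $u=\Psi_0$, $v=\DD_j\Psi_j$ and $\Lambda=|\nabla|-a_j\RR_j$. The commutators $[\DD_0,\DD_j]$ and $[\DD_0,\Lambda]$ consist of the negligible terms listed above. Also
\[
\DD_j\DD_ju\equiv\Delta u+2a_j\pr_ju\equiv-\Lambda^2u .
\]
Hence $\DD_0u\equiv v$ and $\DD_0v\equiv-\Lambda^2u$. No time derivative of an error has been taken here. For $w=v+i\Lambda u$ we obtain $\DD_0w\equiv i\Lambda w$, that is,
\[
\pr_tw\equiv i|\nabla|w-a_0w-ia_j\RR_jw\equiv i|\nabla|w+Vw .
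\]
This proves \eqref{weq}. The bound for $w(0)$ follows from \eqref{low}.

Since $u$ and $v$ are real,
\begin{gather*}
|\nabla|\Psi_0=\operatorname{Im}w+a_j\RR_j\Psi_0,\qquad\pr_j\Psi_j=\operatorname{Re}w-a_j\Psi_j,\\
\pr_i\Psi_j-\pr_j\Psi_i=-P_0(A_i\Phi_j-A_j\Phi_i).
\end{gather*}
The terms containing $a$ or $A$ are $O(\mathsf e)$ in $S_0$, by \eqref{low} and Lemma \ref{bil}. At frequency one a vector field is controlled by its divergence and curl, so \eqref{recover} follows.
\end{proof}

\section{Strichartz estimates without summation over scales}

This section contains the main new estimate. It does not use the wave map equation.

\begin{theorem}\label{strich}
Let $n\ge4$ and let $I$ be a compact interval. Let $A_0,\dots,A_n\in C(I;L^2)$ be real antisymmetric matrices with $\|A\|_Z\le\delta$. Define $V$ by \eqref{V}, with $a=P_{\le-10}A$, and let $U(t,s)$ be the propagator of $\pr_tw=i|\nabla|w+Vw$. Then $U(t,s)$ is unitary on $L^2$. If $\delta$ is small, depending only on $n$ and $L$, then
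\[
\|\Pi U(\cdot,s)f\|_{L^2(I;L^7)}\les\|f\|_{L^2}
\]
uniformly in $I$ and $s\in I$.
\end{theorem}

We expand $U$ in a Dyson series. Its terms are controlled by the next lemma, which adapts to the half-wave group a device of Journ\'e, Soffer and Sogge \cite{JSS} for Schr\"odinger operators. Convexity of $|\xi|$ takes the place of Galilean invariance.

\begin{lemma}\label{chain}
Let $\nu_0,\dots,\nu_m$ belong to a fixed finite family of smooth scalar symbols supported in $\frac18\le|\xi|\le8$. Let $\tau_j\ge0$ with $\tau=\sum_j\tau_j\ge1$, and let $h_1,\dots,h_m$ be matrix valued functions on $\R^n$. Then the operator
\begin{equation}\label{Q}
Q=\nu_me^{i\tau_m|\nabla|}\,h_m\,\nu_{m-1}e^{i\tau_{m-1}|\nabla|}\cdots h_1\,\nu_0e^{i\tau_0|\nabla|}
\end{equation}
satisfies
\[
\|Q\|_{L^1\to L^\infty}\le C^{m+1}\tau^{-\frac{n-1}2}\prod_{j=1}^m\|\hat h_j\|_{L^1},
\]
where $C$ does not depend on $m$.
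\end{lemma}

\begin{proof}
Write each $h_j$ as a superposition of exponentials $e^{i\eta_j\cdot x}$. Moving an exponential to the left of a multiplier translates the symbol. With $\zeta_0=0$ and $\zeta_j=\eta_1+\dots+\eta_j$, it therefore suffices to prove
\[
\Big|\int e^{i(x\cdot\xi+\tau\Omega(\xi))}\prod_{j=0}^m\nu_j(\xi+\zeta_j)\,d\xi\Big|\le C^{m+1}\tau^{-\frac{n-1}2},\qquad\Omega(\xi)=\sum_j\frac{\tau_j}\tau|\xi+\zeta_j|,
\]
uniformly in $x$ and the $\zeta_j$. Any fixed $C^N$ norm of the amplitude is at most $C^{m+1}$. By a partition of unity with $O(1)$ elements, we may restrict $\xi$ to a ball of small fixed radius about a point $\xi_*$ in the support of the amplitude.

On this ball all the $|\xi+\zeta_j|$ lie in $[\frac1{16},16]$. So the derivatives of $\Omega$ are bounded independently of all parameters. Let $\omega_j$ be the direction of $\xi_*+\zeta_j$. Then
\[
\nabla^2\Omega(\xi_*)=(\operatorname{tr}M)\,\mathrm{Id}-M,\qquad M=\sum_j\frac{\tau_j\,\omega_j\otimes\omega_j}{\tau|\xi_*+\zeta_j|}\ge0,\qquad\operatorname{tr}M\ge\tfrac18 .
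\]
Let $H$ be the hyperplane orthogonal to a top eigenvector of $M$. On $H$ we have $M\le\frac12\operatorname{tr}M$. If the radius is small enough, it follows that $\nabla^2\Omega|_H\ge\frac1{32}$ throughout the ball.

On each slice parallel to $H$, the phase is thus $\tau$ times a uniformly convex function of $n-1$ variables, whose derivatives of order at least two are uniformly bounded. Its gradient at $\xi$ is $\gtrsim|\xi-\xi_0|$, where $\xi_0$ minimizes the length of the gradient on the slice. Integration by parts in the region $|\xi-\xi_0|\ge\tau^{-1/2}$ gives the usual bound $\tau^{-(n-1)/2}$, times a fixed $C^N$ norm of the amplitude. We conclude by integrating over the slices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strich}]
The operator $V(t)$ is bounded, skew-adjoint and norm continuous in $t$. Hence $U$ is unitary, and for $s<t$ it is given by the norm convergent series
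\begin{equation}\label{dyson}
U(t,s)=\sum_{m\ge0}\ \int_{s<t_1<\dots<t_m<t}e^{i(t-t_m)|\nabla|}V(t_m)\cdots V(t_1)e^{i(t_1-s)|\nabla|}\,dt_1\cdots dt_m .
\end{equation}
By the $TT^*$ argument and the identity $U(t,s)^*=U(s,t)$, it suffices to prove
\begin{equation}\label{TT}
\Big|\iint_{s<t}\langle\Pi U(t,s)\Pi f(s),g(t)\rangle\,ds\,dt\Big|\les\|f\|_{L^2L^{7/6}}\|g\|_{L^2L^{7/6}}
\end{equation}
for $f,g$ supported in $I$.

As in \cite{KT}, we decompose dyadically in $t-s$. Up to a null set, $\{s<t\}$ is the disjoint union of the squares $J\times J'$ in which $J<J'$ are non-adjacent dyadic intervals of equal length $2^l$ with adjacent parents. The squares with $l<0$ lie in $\{|t-s|\le2\}$. Their total contribution is acceptable, because $\|\Pi U(t,s)\Pi\|_{L^{7/6}\to L^7}\les1$ by unitarity and Bernstein's inequality.

Fix a square with $l\ge0$. Let $\mathcal B_{J,J'}$ be its contribution to \eqref{TT}, and let $J^*$ be the part of $I$ in the convex hull of $J\cup J'$. Then $|J^*|\le2^{l+2}$, and $t-s\ge2^l$ on the square.

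Insert \eqref{dyson}. Each $V(t_j)$ is a sum of $2n+1$ operators of the form $\mu\,a_\alpha(t_j)\,\mu'$, with symbols $\mu,\mu'$ from a fixed finite family. Also $a=\sum_{k\le-10}P_{[k-2,k+2]}P_kA$. Fix $m$, times $t_1<\dots<t_m$ in $J^*$, one summand of each $V(t_j)$, and integers $k_1,\dots,k_m\le-10$. The corresponding term is the value at $h_j=P_{k_j}A_{\alpha_j}(t_j)$ of the multilinear form
\[
\Xi(f,g,h_1,\dots,h_m)=\int_{J'\cap\{t>t_m\}}\int_{J\cap\{s<t_1\}}\langle Q_{t,s}f(s),g(t)\rangle\,ds\,dt .
\]
Here $Q_{t,s}$ is the operator \eqref{Q} with $P_{[k_j-2,k_j+2]}h_j$ in place of $h_j$, and $\tau_0,\dots,\tau_m$ are the successive differences of $s,t_1,\dots,t_m,t$. When $m=0$ the integral is over $J\times J'$.

We estimate $\Xi$ in two ways. Only the first and last factors of $Q_{t,s}$ depend on $s$ and $t$. Applying \eqref{KT} to these and $L^2$ bounds to the others, we get
\[
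|\Xi|\le C^{m+1}\|f\|_{L^2L^{6/5}}\|g\|_{L^2L^{6/5}}\prod_j\|h_j\|_{L^\infty}.
\]
On the other hand, the Fourier transform of $P_{[k-2,k+2]}h$ has $L^1$ norm $\les2^{kn/2}\|h\|_{L^2}$. So Lemma \ref{chain} and the Cauchy--Schwarz inequality in $s$ and $t$ give
\[
|\Xi|\le C^{m+1}2^{-l\frac{n-3}2}\|f\|_{L^2L^1}\|g\|_{L^2L^1}\prod_j2^{k_jn/2}\|h_j\|_{L^2}.
\]
We interpolate in all $m+2$ arguments, with weight $\frac17$ on the second bound. Multilinear complex interpolation \cite[Theorem 4.4.1]{BL} bounds the interpolated norm by the weighted geometric mean of the two norms. Since $n\ge4$, we obtain
\[
|\Xi|\le C^{m+1}2^{-l/14}\|f\|_{L^2(J;L^{7/6})}\|g\|_{L^2(J';L^{7/6})}\prod_j2^{k_jn/14}\|h_j\|_{L^{14}}.
\]

Now sum over the $k_j$ and the summands of $V$, and integrate in the $t_j$. The ordering of the times gives a factor $1/m!$. Summing over $m$, we find
\[
|\mathcal B_{J,J'}|\les2^{-l/14}e^{CW}\|f\|_{L^2(J;L^{7/6})}\|g\|_{L^2(J';L^{7/6})},
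\]
where
\[
W=\sum_{k\le-10}2^{kn/14}\|P_kA\|_{L^1(J^*;L^{14})}.
\]
By Bernstein's inequality, the $L^1L^7$ part of the $Z$ norm bounds the $k$th term of $W$ by $C\delta$. The $L^\infty L^2$ part bounds it by $C\delta2^k|J^*|$. Therefore
\[
W\les\delta\sum_{k\le0}\min(1,2^{k+l})\les\delta(1+l).
\]
For small $\delta$ this gives $2^{-l/14}e^{CW}\les2^{-l/28}$. Each dyadic interval occurs in a bounded number of squares. We may thus sum over the squares of side $2^l$ by Cauchy--Schwarz, and then over $l\ge0$. This proves \eqref{TT}.
\end{proof}

\begin{proof}[Proof of the Main Proposition]
By Lemma \ref{conn}, Theorem \ref{strich} applies. Together with Duhamel's formula, Minkowski's inequality and \eqref{weq}, it gives $\|w\|_{S_0}\les\|\Psi(0)\|_{L^2}+\mathsf e$. By \eqref{recover} and scaling,
\[
\Phi^S_k\les2^{k(\frac n2-1)}\|P_k\Phi(0)\|_{L^2}+\delta\,\big(\KK(\Phi^S+A^Z)\big)_k\qquad(k\in\mathbb Z).
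\]
Take the $\ell$ norm, use Lemma \ref{conn}, and absorb the last term.
\end{proof}

\section{The Coulomb frame and the proof of the Main Theorem}

We follow the continuity method of Uhlenbeck \cite{U}. Her theorem does not apply directly, since our curvature need not be small in $L^{n/2}$.

Real interpolation of Sobolev embeddings gives $B\subset L^{n,\infty}$. The H\"older and Sobolev inequalities in Lorentz spaces \cite{O} then yield, for $p\in\{2,2n\}$,
\begin{equation}\label{lor}
\|f\omega\|_{L^2}\les\|f\|_{L^{n,\infty}}\|\nabla\omega\|_{L^2},\qquad\||\nabla|^{-1}(fh)\|_{L^p}\les\|f\|_{L^{n,\infty}}\|h\|_{L^p}.
\end{equation}
Here $\omega\in L^{2n/(n-2)}$. For integers $m>n/2$ let
\[
X^m=\{\omega\in L^{2n/(n-2)}:\nabla\omega\in H^m\}.
\]
This is a Banach algebra of bounded functions, and it acts on $H^m$ by multiplication.

Let $A^\circ\in H^\infty$ be a spatial connection. For $g:\R^n\to SO(L)$ put
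\[
b=g^{-1}A^\circ g,\qquad G=g^{-1}\nabla g,\qquad A_x=b+G .
\]
We call $g$ a \emph{Coulomb gauge} if $g-\mathrm{Id}\in X^m$ for all $m$ and $\pr_jA_j=0$. In that case $\pr_jG_j=-\pr_jb_j$. Since also $\pr_iG_j-\pr_jG_i=-[G_i,G_j]$, we have
\begin{equation}\label{G}
G_j=-\Delta^{-1}\big(\pr_j\pr_ib_i+\pr_i[G_i,G_j]\big).
\end{equation}

\begin{lemma}\label{gauge}
There is $\delta_0>0$ with the following property. Let $A^\circ\in C^\infty([0,T];H^\infty)$, and let $g(0)$ be a Coulomb gauge for $A^\circ(0)$ with $\|A_x(0)\|_B<\delta_0$. Then $g(0)$ extends to a family of Coulomb gauges on an interval $[0,T_1]$, smooth in $t$ with values in every $\mathrm{Id}+X^m$. Moreover, either $T_1=T$ or $\|A_x(T_1)\|_B=\delta_0$. The extension is unique while $\|A_x\|_B\le\delta_0$.
\end{lemma}

\begin{proof}
Fix an integer $m_1>n/2$. We first derive bounds for any $g\in\mathrm{Id}+X^{m_1}$ with $\pr_jA_j=0$ and $\|A_x\|_B\le2\delta_0$.

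We have $|b|=|A^\circ|$ and $|G|^2\le|A_x||G|+|A_x||b|+|b|^2$. Thus \eqref{G} and \eqref{lor} give
\[
\|G\|_{L^p}\le C(A^\circ)+C\delta_0\|G\|_{L^p},\qquad p=2,\ 2n,
\]
and these two norms are bounded. By \eqref{G}, $\nabla G$ is a singular integral of $\nabla b$ and $[G,G]$, and $\nabla b=g^{-1}(\nabla A^\circ)g+[b,G]$. Hence $\nabla G\in L^2\cap L^n$, so that $G\in L^p$ for all $2\le p<\infty$. By the same formulas, bounds for $G$ in $W^{m,p}$ for all such $p$ imply bounds in $W^{m+1,p}$ for all such $p$. So $g-\mathrm{Id}$ is bounded in every $X^m$, and $A_x$ in every $H^m$, by constants depending only on $m$ and $A^\circ$.

Next consider $\mathcal L\omega=\omega+\Delta^{-1}\pr_j[A_j,\omega]$. By \eqref{lor}, $\|\nabla\omega\|_{L^2}\le2\|\nabla\mathcal L\omega\|_{L^2}$ if $\delta_0$ is small. For $m\ge m_1$,
\[
\|[A_x,\omega]\|_{H^m}\le C(m,A^\circ)\|\nabla\omega\|_{H^{m-1}}.
\]
Interpolating between $L^2$ and $H^m$, we get $\|\omega\|_{X^m}\le C(m,A^\circ)\|\mathcal L\omega\|_{X^m}$. The same estimate holds with $\lambda A_x$ in place of $A_x$, for $0\le\lambda\le1$. By the method of continuity, $\mathcal L$ is invertible on $X^m$.

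Suppose $g_1$ is a Coulomb gauge at time $t_1$ with $\|A_x\|_B\le\delta_0$. Substitute $g=g_1e^\omega$ in the equation $\Delta^{-1}\pr_jA_j=0$. The left side is a smooth map of $(\omega,t)\in X^m\times[0,T]$ into $X^m$, and its $\omega$-derivative at $(0,t_1)$ is $\mathcal L$. The implicit function theorem in $X^{m_1}$ gives a locally unique smooth family near $t_1$. By the bounds above, each member lies in every $\mathrm{Id}+X^m$. The implicit function theorem in $X^m$, applied at each time, and local uniqueness show that the family is smooth in each of these spaces.

Finally, let $[0,T_1)$ be the maximal interval on which the family exists with $\|A_x\|_B<\delta_0$. There $\omega=g^{-1}\pr_tg$ solves
\[
\mathcal L\omega=-\Delta^{-1}\pr_j(g^{-1}\pr_tA^\circ_j\,g),
\]
so it is bounded in every $X^m$. Hence $g(t)$ converges as $t\to T_1$. The previous paragraph continues the family smoothly to a neighborhood of $T_1$ in $[0,T]$. Maximality gives the stated alternative.
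\end{proof}

\begin{proof}[Proof of the Main Theorem]
For a framed target, $A^\circ=\Gamma(\varphi)*\Phi^\circ$, where the connection coefficients $\Gamma$ of the frame have bounded derivatives. Lemma \ref{mult}, with $\Theta=\Phi^\circ$, gives $\|A^\circ\|_{\ell B}\les\|\Phi^\circ\|_{\ell B}$. So in all cases, with
\[
N_\ell=\|\Phi^\circ\|_{\ell B}+\|A^\circ\|_{\ell B},
\]
the quantity $N_\ell$ is bounded by a constant times the corresponding norm of $\phi[0]$. In particular $\|\Phi^\circ\|_B+\|A^\circ\|_B\les\eps$.

\emph{The initial frame.} Apply Lemma \ref{gauge} to the path $\tau A^\circ$, $0\le\tau\le1$, starting from $g=\mathrm{Id}$. We have $\nabla g=gG$. While $\|G\|_B\le1$, Lemma \ref{mult} therefore applies to $g$ and to its transpose $g^{-1}$, and gives $\|b\|_{\ell B}\les N_\ell+\eps\|G\|_{\ell B}$. By \eqref{G} and Lemma \ref{bil},
\[
\|G\|_{\ell B}\les N_\ell+(\eps+\|G\|_B)\|G\|_{\ell B}.
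\]
Continuity in $\tau$ yields $\|G\|_B\les\eps$, and then $\|G\|_{\ell B}\les N_\ell$. Thus $\|A_x\|_B\les\eps$ along the path, and for small $\eps$ the path reaches $\tau=1$. In the resulting frame $\Phi(0)=g^{-1}\Phi^\circ$, so
\begin{equation}\label{init}
\|\Phi(0)\|_{\ell B}+\|A_x(0)\|_{\ell B}\les N_\ell .
\end{equation}

\emph{The frame at later times.} Let $T<T^*$. Extend the frame of Definition \ref{data} by parallel transport in $t$, and keep the notation $\Phi^\circ,A^\circ$. Then $A^\circ_0=0$ and $\pr_tA^\circ_j=F^\circ_{0j}$.

By Theorem \ref{local}, all covariant derivatives of $\Phi^\circ$ and $F^\circ$ lie in $L^\infty([0,T];L^2\cap L^\infty)$. If the ordinary derivatives of $A^\circ$ of order less than $m$ lie in this space, then so do those of $\Phi^\circ$ and $F^\circ$ of order at most $m$. Integrating in $t$, the same holds for those of $A^\circ$ of order $m$. By induction, $\Phi^\circ,A^\circ\in C^\infty([0,T];H^\infty)$.

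Apply Lemma \ref{gauge} to $A^\circ(t)$, starting from the gauge just constructed, and rotate the frame by $g(t)$. This gives a Coulomb frame on some interval $[0,T_1]$. The only point to check is that $A_0=g^{-1}\pr_tg$ lies in $C([0,T_1];L^2)$. Since $n\ge4$, we have $A_0\in X^m\subset L^n$. So $F_{j0}-[A_j,A_0]$ is continuous in time with values in $L^{2n/(n+2)}$, and the claim follows from \eqref{ell}.

\emph{The continuity argument.} Let $\delta(T')$ be the quantity \eqref{boot} on $[0,T']$, for $T'\le T_1$. It is continuous in $T'$, because each dyadic term is continuous and these terms tend to zero uniformly as $|k|\to\infty$. By \eqref{init}, $\delta(0)\les\eps$. By the Main Proposition, $\delta(T')\le\delta_1$ implies $\delta(T')\les\eps$.

For small $\eps$ we conclude that $\delta(T_1)\les\eps$. In particular $\|A_x(T_1)\|_B<\delta_0$, which forces $T_1=T$. Hence, for every $T<T^*$,
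\begin{equation}\label{final}
\|\Phi\|_{\ell S}+\|A\|_{\ell S}\les N_\ell\qquad\text{on }[0,T].
\end{equation}
The choice $\sigma=q=1$ bounds $\|\pr\phi\|_{L^\infty L^\infty}$ independently of $T$. Theorem \ref{local} gives $T^*=\infty$, and \eqref{final} contains \eqref{bound}.

For a framed target, the components $\langle\pr\phi,e_a\rangle$ are obtained by multiplying $\Phi$ by the components of $e_a$ in the Coulomb frame. By Lemma \ref{mult}, their $\ell S$ norms are also $O(N_\ell)$.
\end{proof}

\section{Rough data and self-similar solutions}

Now let $\NN\subset\R^L$ be compact, framed as in Remark \ref{examples}. Let $\pi_y$ be the orthogonal projection onto $T_y\NN$, and extend $\II_y$ to $\R^L$ by composing with $\pi_y$.

The next lemma starts from the difference estimate of Shatah and Struwe \cite{SS}. That estimate needs $\pr\phi\in L^2L^{2n}$, which is not available here. We compensate by a frequency truncation in the spirit of Yudovich's uniqueness argument \cite{Y}.

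\begin{lemma}\label{stab}
There is $\eps_1>0$ with the following property. Let $u,v$ be weak solutions with $\|\pr u\|_S,\|\pr v\|_S\le\eps_1$, and let $w=u-v$. For $T,\rho\ge1$ put
\[
\Sigma_t=\{|x|\le\rho+T-t\},\qquad\mathcal E(t)^2=\int_{\Sigma_t}\big(|\pr w|^2+|w|^2\big)\,dx .
\]
If $\mathcal E(0)\le1$, then $\sup_{0\le t\le T}\mathcal E(t)\le C_{T,\rho}\,\mathcal E(0)^{1/2}$.
\end{lemma}

\begin{proof}
The $S$ norm controls $z=(\pr u,\pr v)$ locally in $L^2L^7$. So $\Box w$ is locally in $L^1L^2$, and the energy inequality on cones is valid. We have
\[
\Box w=(\II_u-\II_v)(\pr^\alpha u,\pr_\alpha u)+\II_v(\pr^\alpha u+\pr^\alpha v,\pr_\alpha w).
\]
The last term is normal to $\NN$ at $v$, and $(1-\pi_v)\pr_tw=(\pi_u-\pi_v)\pr_tu$. Therefore
\[
|\Box w\cdot\pr_tw|\les|w|\,|\pr w|\,|z|^2 .
\]

Split $z$ at frequency $2^K$, with $K\ge0$. For the low part use $\|w\|_{L^{2n/(n-2)}(\Sigma_t)}\les\mathcal E(t)$; the constant is uniform because $\Sigma_t$ has radius at least one. For the high part use $|w|\les1$. This gives the integrated form of
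\[
\mathcal E'\le\big(1+C\|P_{\le K}z\|^2_{L^{2n}}\big)\mathcal E+C\|P_{>K}z\|^2_{L^4(\Sigma_t)}.
\]
By Bernstein's inequality, $\|P_kz\|^2_{L^2([0,T];L^{2n})}\les\eps_1^2\min(1,2^kT)$. The Littlewood--Paley inequality then gives
\[
\int_0^T\|P_{\le K}z\|^2_{L^{2n}}dt\les\eps_1^2\big(K+\log(2+T)\big).
\]
Also $\|P_{>K}z\|_{L^2L^7}\les2^{-K/14}$, so the integral of the last term in the differential inequality is at most $C_{T,\rho}2^{-K/7}$. For small $\eps_1$, Gronwall's inequality yields
\[
\mathcal E(t)\le C_{T,\rho}\,2^{K/14}\big(\mathcal E(0)+2^{-K/7}\big).
\]
Choose $2^{-K/7}\sim\mathcal E(0)$, or let $K\to\infty$ if $\mathcal E(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
Uniqueness follows from Lemma \ref{stab}. For existence we approximate the data. Let
\[
\theta_k=2^{k(n/2-1)}\|P_k(\psi,\nabla\varphi)\|_{L^2}\le\eps .
\]
As in \cite{SU}, mollifications of $\varphi$ stay close to $\NN$. Indeed, averaging $|P_{\le k}\varphi(x)-\varphi(y)|$ over $|y-x|\le2^{-k}$ gives
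\begin{equation}\label{near}
\operatorname{dist}(P_{\le k}\varphi(x),\NN)\les2^{-k}\|\nabla P_{\le k}\varphi\|_{L^\infty}+2^{kn/2}\|P_{>k}\varphi\|_{L^2}\les\eps .
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For an integer $K\ge1$ put $\chi_k(x)=\chi(2^k(|x|-K))$. Then $|\nabla^i\chi_k|\les2^{ik}$, and $\chi_{k-1}=1$ on the support of $\chi_k$. With $c=P_{\le-K}\varphi(0)$, define
\[
\tilde\varphi=c+\chi_{-K}(P_{\le-K}\varphi-c)+\sum_{-K<k\le K}\chi_kP_k\varphi,\qquad\tilde\psi=\sum_{-K<k\le K}\chi_kP_k\psi .
\]
The cutoffs are nested, $\|P_k\varphi\|_{L^\infty}\les\eps$, and $\chi_{-K}$ is supported in $|x|\les2^K$. So at each $x$, the value $\tilde\varphi(x)$ is within $O(\eps)$ of $c$ or of some $P_{\le k}\varphi(x)$. By \eqref{near} it is within $O(\eps)$ of $\NN$.

Let $\theta'_k=\theta_k$ for $k>-K$, let $\theta'_{-K}=\sup_j\theta_j$, and let $\theta'_k=0$ for $k<-K$. The summand $f_k$ of $\tilde\varphi-c$ which contains $\chi_k$ satisfies
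\[
\|\nabla^if_k\|_{L^2}\les2^{k(i-n/2)}\theta'_k,\qquad0\le i\le m_0 .
\]
The summands of $\tilde\psi$ satisfy the same bound with an extra factor $2^k$. Using $i=0$ when $k\ge j$ and $i=m_0$ when $k<j$, we get
\[
2^{j(n/2-1)}\|P_j(\tilde\psi,\nabla\tilde\varphi)\|_{L^2}\les(\KK\theta')_j .
\]

Let $\varphi^K$ be the nearest point projection of $\tilde\varphi$ to $\NN$, and let $\psi^K=\pi_{\varphi^K}\tilde\psi$. These data are smooth, with $\varphi^K$ constant and $\psi^K=0$ outside a compact set. Lemma \ref{mult}, with $\Theta=\nabla\tilde\varphi$, gives
\[
\|(\psi^K,\nabla\varphi^K)\|_{\ell B}\les\|\theta'\|_\ell .
\]
Here $\sup\theta'\le\eps$ and $\limsup_{K\to\infty}\|\theta'\|_\ell\les\|\theta\|_\ell$. On $|x|\le K$ we have $\tilde\varphi=P_{\le K}\varphi$ and $\tilde\psi=P_{(-K,K]}\psi$. Hence $(\varphi^K,\psi^K)\to(\varphi,\psi)$ in $H^1_{loc}\times L^2_{loc}$.

For small $\eps$, the Main Theorem and the last paragraph of its proof give global smooth solutions $\phi^K$ with $\|\pr\phi^K\|_{\ell S}\les\|\theta'\|_\ell$. In particular $\|\pr\phi^K\|_S\les\eps$, which we may assume is below $\eps_1$. By Lemma \ref{stab}, the $\phi^K$ converge in $C_tH^1_{loc}\cap C^1_tL^2_{loc}$, locally uniformly in time. This suffices to pass to the limit in the equation.

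The $\pr\phi^K$ are bounded in $L^\infty L^{n,\infty}$, so $P_k\pr\phi^K\to P_k\pr\phi$ pointwise. Fatou's lemma gives $\|\pr\phi\|_{\ell S}\les\|\theta\|_\ell$, which contains both of the asserted bounds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{selfsim}]
The function $f=(\psi,\nabla\varphi)$ is homogeneous of degree $-1$, so $\|f\|_B=\|P_0f\|_{L^2}$. Since $\chi(|x|)f\in L^1$ and $\nabla^n\big((1-\chi(|x|))f\big)\in L^2$, we have $\|f\|_B\les\|f\|_{C^n(\mathbb S^{n-1})}$. Thus Theorem \ref{rough} applies.

For $\lambda>0$, the map $\phi(\lambda t,\lambda x)$ is a weak solution with the same data. The $S$ norm of its gradient is at most $C\|\pr\phi\|_S$, with $C$ independent of $\lambda$. For sufficiently small data this is below $\eps_1$, and the two solutions coincide by uniqueness.
\end{proof}

\end{document}
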